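\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\A{\mathcal{A}}
\newcommand\Hi{\mathcal{H}}
\newcommand\K{\mathcal{K}}
\newcommand\W{\mathcal{W}}
\newcommand\h{\mathfrak{h}}
\newcommand\BB{\mathbf{B}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\begin{center}
\large\bf The norm of polynomials in $q$-commuting operators and in SYK matrices
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
We prove that the Fock representation of the universal $C^*$-algebra of the $q$-commutation relations is faithful for every $-1<q<1$. This has been known for $|q|<\sqrt2-1$ since the 1994 work of J{\o}rgensen, Schmitt and Werner. Our result covers all Yang--Baxter deformations of norm less than one and allows coefficients in any commuting $C^*$-algebra. We then prove that independent Sachdev--Ye--Kitaev matrices converge strongly to a $q$-Gaussian system in the double-scaling limit. Hence $q$-Gaussian systems have strongly convergent matrix models for all $-1<q<1$.

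Both proofs resemble an argument of Parraud. A product whose factors appear in the wrong order is rewritten as an ordered product on a space with additional tensor legs. The loss is polynomial in the degree, and it disappears on passing to high powers.
\end{abstract}

\section{Introduction}

Fix $-1<q<1$. This paper is about $d$-tuples of bounded operators which satisfy, exactly or approximately,
\begin{equation}\label{qccr}
a_i^*a_j=\delta_{ij}+q\,a_ja_i^*,\qquad 1\le i,j\le d.
\end{equation}
Bo\.zejko and Speicher \cite{BS91} constructed a solution $(\ell_1,\dots,\ell_d)$ on a deformed Fock space. The operators $s_i=\ell_i+\ell_i^*$ form a \emph{$q$-Gaussian system}. We consider two questions. Does every polynomial in a solution of \eqref{qccr} have its largest norm in the Fock solution? Can the norms of all polynomials in $(s_1,\dots,s_d)$ be approximated by those of one sequence of tuples of matrices? Both were known to have a positive answer for $|q|<\sqrt2-1$, by \cite{JSW94} and \cite{CC} respectively. We answer both for all $q$.

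The method has a parallel in Parraud's work \cite{Par} on operator-valued polynomials in GUE matrices. He has to bound products in which the semicircular factors are permuted relative to their coefficients. He cuts the words according to which pieces are contracted with each other and gives each contraction its own tensor leg. The permuted product then becomes an ordinary product of bounded operators \cite[Proposition 3.3, Lemma 3.7 and Theorem 1.5]{Par}. The price is polynomial in the degree, whatever the coefficient algebra, so it is harmless for high moments. We do not quote his estimates, but we use a similar mechanism twice.
\begin{itemize}
\item In an arbitrary solution of \eqref{qccr}, we cut the product of an annihilation word and a creation word into contracted and uncontracted pieces. The uncontracted pieces come out in the wrong order. With one more group of tensor legs, they become an exchange of two blocks of $r$ legs, which has norm $|q|^{r^2}$. This leads to a comparison with the Fock norm that loses the square of the degree.
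\item For SYK matrices, the error in \eqref{qccr} is governed by a similar permuted product. The same rewriting bounds it by neighbouring quantities of the same kind, and a discrete maximum principle closes the resulting inequalities.
\end{itemize}

\subsection{The norm in an arbitrary representation}

Let $\Hi=\C^d$, with basis $e_1,\dots,e_d$. A \emph{twist} is a self-adjoint operator $T$ on $\Hi\otimes\Hi$ with $\norm T<1$ and
$$(T\otimes1)(1\otimes T)(T\otimes1)=(1\otimes T)(T\otimes1)(1\otimes T).$$
The \emph{Wick algebra} $\W_T$ of \cite{JSW95} is the unital $*$-algebra generated by $a_1,\dots,a_d$ subject to
\begin{equation}\label{wick}
a_i^*a_j=\delta_{ij}+\sum_{k,l}\langle e_i\otimes e_k,\,T(e_j\otimes e_l)\rangle\,a_ka_l^*.
\end{equation}
When $T$ is $q$ times the flip, this is \eqref{qccr}. The mixed relations $a_i^*a_j=\delta_{ij}+q_{ij}a_ja_i^*$, with $q_{ji}=\overline{q_{ij}}$ and $|q_{ij}|<1$, are another example. Representations are always unital and by bounded operators. We write $C^*(\W_T)$ for the universal $C^*$-algebra and $\pi_F$ for the Fock representation, which is recalled in Section \ref{sec:frame}.

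For a unital $C^*$-algebra $\A$ and $x=\sum_\nu b_\nu\otimes x_\nu\in\A\otimes\W_T$, we let $\norm x_F$ be the norm of $\sum_\nu b_\nu\otimes\pi_F(x_\nu)$ in the minimal tensor product.

\begin{theorem}\label{thm:faithful}
Consider the following data:
\begin{itemize}
\item a twist $T$ and a representation $\pi$ of $\W_T$ on a Hilbert space $\K$,
\item a unital $C^*$-algebra $\A\subset B(\K)$ which commutes with $\pi(\W_T)$,
\item an element $x=\sum_\nu b_\nu\otimes x_\nu$ of $\A\otimes\W_T$, for which we set $\widehat\pi(x)=\sum_\nu b_\nu\pi(x_\nu)$.
\end{itemize}
Then $\norm{\widehat\pi(x)}\le\norm x_F$. Consequently $\pi_F$ is faithful on $C^*(\W_T)$, and $C^*(\W_T)$ is nuclear.
\end{theorem}

J{\o}rgensen, Schmitt and Werner \cite{JSW94} proved that the universal algebra of \eqref{qccr} is the Cuntz--Toeplitz algebra when $|q|<\sqrt2-1$. Later progress concerned its image under $\pi_F$. Dykema and Nica \cite{DN} identified that image for $|q|<0.44$, Kennedy and Nica \cite{KN} proved that it is always exact, and Kuzmin \cite{Kuz} proved that it is the Cuntz--Toeplitz algebra for every $|q|<1$. Faithfulness of $\pi_F$ is stated in \cite{Kuz} as expected but unproved. It was known on the $*$-algebra $\W_T$ \cite{JPS}, and at the $C^*$-level for $q_{ij}$-commuting isometries \cite{KP}. Together with Kuzmin's theorem, Theorem \ref{thm:faithful} completes the picture.

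\begin{cor}\label{cor:cuntz}
For all $d\ge2$ and $-1<q<1$, the universal $C^*$-algebra of \eqref{qccr} is isomorphic to the Cuntz--Toeplitz algebra on $d$ generators.
\end{cor}

Twists of norm exactly one are not covered by our argument.

\subsection{Strong convergence of SYK matrices}

For even $N$, let $\psi_1,\dots,\psi_N$ be anticommuting self-adjoint unitaries on $\C^{2^{N/2}}$. For $I=\{x_1<\dots<x_k\}\subset[N]$, set $\psi_I=\mathbf i^{k(k-1)/2}\psi_{x_1}\cdots\psi_{x_k}$. Independent \emph{SYK matrices} of order $k$ are
$$X_i^N=\binom Nk^{-1/2}\sum_{|I|=k}g_{i,I}\,\psi_I,\qquad 1\le i\le d,$$
where the $g_{i,I}$ are independent standard real Gaussian variables. We write $\tr$ for the normalized trace and $\tau$ for the vacuum state.

\begin{theorem}\label{thm:syk}
Consider the following data:
\begin{itemize}
\item integers $k=k_N$ of constant parity with $k^2/N\to\alpha\in(0,\infty)$,
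\item a $d$-tuple $X^N$ of independent SYK matrices of order $k$,
\item a $q$-Gaussian system $s=(s_1,\dots,s_d)$, where $q=(-1)^ke^{-2\alpha}$.
\end{itemize}
Then almost surely, for every noncommutative polynomial $F$,
$$\tr F(X^N)\to\tau(F(s))\qquad\text{and}\qquad\norm{F(X^N)}\to\norm{F(s)}.$$
Moreover, let $F_N$ be deterministic polynomials of bounded degree, with coefficients of uniformly bounded norm in $M_{D_N}(\C)$. If $\log D_N\le N^C$ for some constant $C$, then almost surely
\begin{equation}\label{upper}
\limsup_{N\to\infty}\Big(\norm{F_N(X^N)}-\norm{F_N(s)}\Big)\le0.
\end{equation}
\end{theorem}

Every nonzero $q\in(-1,1)$ occurs in this theorem, and $q=0$ is the theorem of Haagerup and Thorbj{\o}rnsen \cite{HT}. Thus $C^*(s_1,\dots,s_d)$ is an MF algebra for all $d$ and all $|q|<1$.

Strongly convergent models were previously available for $|q|$ below a threshold depending on $d$, by free transport \cite{GS}, and for $|q|<\sqrt2-1$, by Caspers and Chen \cite{CC}. Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{Kikuchi} treat a single variable with directed Kikuchi matrices, and they list the case of several variables and larger $q$ as open. We do not address their conjecture on Kikuchi matrices themselves.

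For the SYK model, convergence of moments is due to Feng, Tian and Wei \cite{FTW}, following Erd\H{o}s and Schr\"oder \cite{ES}, and to Pluma and Speicher \cite{PS} for several matrices. Basu, Kothari and Midha \cite{BKM} studied the norm of a single SYK matrix through twisted bosons. Bounding moments of order $p$ by an operator norm on the space of at most $p$ bosons is the method of \cite{Fock}. We use both devices. The additional difficulty here is that we need the relations \eqref{qccr} to hold in norm on more than $N$ bosons, whereas the direct estimate of the error becomes useless at $\sqrt N$ bosons. Proposition \ref{prop:boot} reaches any polynomial number of them.

\subsection{An operator inequality}

Theorem \ref{thm:faithful} is deduced from a statement which looks weaker.

\begin{theorem}\label{thm:ineq}
For each $\theta<1$ there is a constant $K_\theta$ with the following property. In the setting of Theorem \ref{thm:faithful}, if $\norm T\le\theta$ and $x$ has degree at most $L$ in the $a_i$ and $a_i^*$, then
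$$\norm{\widehat\pi(x)}\le K_\theta\,(L+1)^2\,\norm x_F.$$
\end{theorem}

The constant depends neither on $d$ nor on $\A$. Like Theorem 1.5 of \cite{Par}, this is a relative of Haagerup's inequality \cite{Haa}. Inside the Fock representation, inequalities of this type are due to Bo\.zejko \cite{Boz} and, with operator coefficients, to Nou \cite{Nou}. Removing a polynomial loss by taking powers is classical; see \cite{Miy} for $q$-Gaussians. What is new is that $\pi$ is arbitrary, so that no vacuum vector is available.

\section{Framework and standard properties}\label{sec:frame}

\subsection{Permutations and the twisted Fock space}

Fix a twist $T$ with $\norm T\le\theta<1$. Inner products are antilinear in the first variable. We write $\Hi^n=\Hi^{\otimes n}$, $1_n$ for its identity, and $T_i$ for $T$ acting on the legs $i$ and $i+1$.

We think of a permutation $\sigma$ as a rearrangement of $n$ items. For a reduced decomposition of $\sigma$ into adjacent transpositions, the corresponding product $T_\sigma$ of the $T_i$ depends only on $\sigma$, by the braid relation. We have $T_\sigma^*=T_{\sigma^{-1}}$ and $\norm{T_\sigma}\le\theta^{\mathrm{inv}(\sigma)}$, where $\mathrm{inv}$ counts inversions. We shall constantly use the following rule:
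\begin{equation}\label{rule}
T_{\sigma_1}\cdots T_{\sigma_r}=T_{\sigma_1\cdots\sigma_r}\quad\text{if no pair of items is exchanged by more than one factor.}
\end{equation}

The operator $P_n=\sum_\sigma T_\sigma$ is positive and invertible \cite{BS94}. Let $U_{i,j}$ be the sum of $T_\sigma$ over the $\binom{i+j}i$ permutations which select $i$ items and bring them in front of the other $j$, keeping the order within each group. Then $U_{i,j}^*$ is the sum over all ways of interleaving the first $i$ items with the last $j$. By \eqref{rule},
\begin{equation}\label{coassoc}
P_{i+j}=(P_i\otimes P_j)U_{i,j},\qquad (U_{h,i}\otimes1_j)U_{h+i,j}=(1_h\otimes U_{i,j})U_{h,i+j}.
\end{equation}
Counting inversions bounds $\norm{U_{i,j}}$ by a Gaussian binomial coefficient, hence by $c_\theta=\prod_{r\ge1}(1-\theta^r)^{-1}$.

The next two lemmas are standard; the first goes back to \cite{Boz}.

\begin{lemma}\label{lem:gram}
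We have $P_{i+j}\le c_\theta\,P_i\otimes P_j$ and $U_{i,j}^*(P_i\otimes P_j)U_{i,j}\le c_\theta\,P_{i+j}$.
\end{lemma}

\begin{proof}
Write $P=P_{i+j}$, $D=P_i\otimes P_j$ and $U=U_{i,j}$. The positive matrix $D^{-1/2}PD^{-1/2}=D^{1/2}UD^{-1/2}$ is similar to $U$, so its norm is at most $c_\theta$. Thus $P\le c_\theta D$. It follows that $U^*DU=PD^{-1}P\le c_\theta P$.
\end{proof}

Let $\beta_r$ on $\Hi^{2r}$ be the operator $T_\sigma$ for the exchange of two consecutive blocks of $r$ items. Let $\Delta_r$ on $\Hi^r$ be the operator $T_\sigma$ for the reversal of $r$ items. Both are self-adjoint, with $\norm{\beta_r}\le\theta^{r^2}$ and $\norm{\Delta_r}\le\theta^{\binom r2}$.

\begin{lemma}\label{lem:inter}
We have $\beta_r(P_r\otimes1_r)=(1_r\otimes P_r)\beta_r$ and $\Delta_rP_r=P_r\Delta_r$.
\end{lemma}

\begin{proof}
Let $1\le i<r$. By \eqref{rule}, $\beta_rT_i=T_{i+r}\beta_r$, which gives the first identity. There is a permutation $\sigma'$ with $\Delta_r=T_{\sigma'}T_i=T_{r-i}T_{\sigma'}$, so $\Delta_rT_i=T_{r-i}\Delta_r$. The second identity follows because $P_r$ is invariant under the substitution $i\mapsto r-i$.
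\end{proof}

Let $\Hi_T^n$ be $\Hi^n$ with the inner product $\langle\xi,P_n\eta\rangle$. The \emph{Fock space} is $\bigoplus_{n\ge0}\Hi_T^n$, with vacuum $\Omega\in\Hi^0$, and $\pi_F(a_i)=\ell_i$ is the map $\xi\mapsto e_i\otimes\xi$. When $T$ is $q$ times the flip, $\tau=\langle\Omega,\cdot\,\Omega\rangle$ is a faithful trace on $C^*(s_1,\dots,s_d)$ \cite{BKS}.

\subsection{Row operators and the normal form}

For a word $u=u_1\dots u_n$, set $a_u=a_{u_1}\cdots a_{u_n}$ and $e_u=e_{u_1}\otimes\dots\otimes e_{u_n}$. Given a representation $\pi$ on $\K$, the \emph{row operators} are
$$A_n:\Hi^n\otimes\K\to\K,\qquad e_u\otimes\xi\mapsto\pi(a_u)\xi.$$
The relations \eqref{wick} read $A_1^*A_1=1+(1_1\otimes A_1)T(1_1\otimes A_1^*)$. Hence $\norm{A_1}^2\le(1-\theta)^{-1}$ in every representation, and $C^*(\W_T)$ exists. In the Fock representation, $A_n$ is the concatenation of tensors. By \eqref{coassoc},
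\begin{equation}\label{adjoint}
A_n^*=(P_n\otimes1_j)U_{n,j}\quad\text{on }\Hi_T^{n+j},
\end{equation}
while $A_n^*$ vanishes on tensors of length less than $n$.

For a matrix $C=(C_{uv})\in B(\Hi^n,\Hi^m)\otimes\A$, we define
$$W(C)=\sum_{u,v}C_{uv}\otimes a_u(a_v)^*,\qquad\text{so that}\qquad\widehat\pi(W(C))=A_m\,C\,A_n^*.$$
Repeated use of \eqref{wick} puts any $x\in\A\otimes\W_T$ of degree at most $L$ in a \emph{normal form}
\begin{equation}\label{normal}
x=\sum_{m+n\le L}W(C_{m,n}),\qquad C_{m,n}\in B(\Hi^n,\Hi^m)\otimes\A.
\end{equation}

\subsection{SYK matrices and twisted bosons}

Let $\K_N^p$ be the space of $\C^{2^{N/2}}$-valued polynomials of degree at most $p$ in the variables $g_{i,I}$, with the Gaussian $L^2$ norm. On polynomials, $b_{i,I}=\partial/\partial g_{i,I}$ has adjoint $b_{i,I}^*=g_{i,I}-b_{i,I}$. These operators satisfy the canonical commutation relations, and $\sum b_{i,I}^*b_{i,I}\le p$ on $\K_N^p$. We set
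$$B_{i,I}=\psi_I\,b_{i,I}\ \text{ if }|I|=k,\qquad B_{i,I}=0\ \text{ otherwise},\qquad c_i=\binom Nk^{-1/2}\sum_IB_{i,I}^*.$$
Multiplication by $X_i^N$ is then $c_i+c_i^*$. For $|I|=|J|=k$, the $\psi_I$ are self-adjoint unitaries with $\psi_I\psi_J=(-1)^{k+|I\cap J|}\psi_J\psi_I$. Therefore
\begin{equation}\label{twisted}
B_{i,I}B_{j,J}^*=\delta_{ij}\delta_{IJ}+(-1)^{k+|I\cap J|}B_{j,J}^*B_{i,I}.
\end{equation}

\subsection{Levels}

Put $\eps=k/N$, so that $N\eps^2\to\alpha$. Let $\h=(\C^2)^{\otimes N}$, with its standard basis $|I\rangle$ indexed by \emph{all} subsets of $[N]$. We also use the following basis of $\C^2$:
$$f_0=\sqrt{1-\eps}\,|0\rangle+\sqrt\eps\,|1\rangle,\qquad f_1=-\sqrt\eps\,|0\rangle+\sqrt{1-\eps}\,|1\rangle.$$
The \emph{level} projection $E_t$ is the projection onto the span of the tensor products of $f_0$ and $f_1$ with exactly $t$ factors $f_1$. Let $\mu(I)=\eps^{|I|}(1-\eps)^{N-|I|}$. A vector in the range of $E_t$ has coordinates $G(I)\sqrt{\mu(I)}$, where $G$ is a polynomial of degree at most $t$ in the indicators $\mathbf 1_{x\in I}$.

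Finally, the \emph{sign operator} on $\h\otimes\h$ is
$$\Gamma\,|I\rangle\otimes|J\rangle=(-1)^{|I\cap J|}\,|I\rangle\otimes|J\rangle.$$
If the factors are grouped by site, then $\Gamma=(1-2hh^*)^{\otimes N}$ with $h=|1\rangle\otimes|1\rangle$.

\section{Proof of the main lemmas}

The first three subsections prepare the proof of Theorem \ref{thm:ineq}. The last two are only needed for Theorem \ref{thm:syk}.

\subsection{The coefficients of the normal form}

We first show that the Fock norm controls each coefficient in \eqref{normal}, with no loss in the degree. The identity \eqref{antipode} below is the antipode formula of a braided tensor algebra \cite{Maj}.

\begin{lemma}\label{lem:coeff}
For $x$ as in \eqref{normal} and all $m,n$,
$$\norm{P_m^{1/2}\,C_{m,n}\,P_n^{1/2}}\le c_\theta\sum_{j\ge0}\theta^{\binom j2}\,\norm x_F.$$
In particular $\pi_F$ is injective on $\W_T$.
\end{lemma}

\begin{proof}
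We begin with the identity
\begin{equation}\label{antipode}
\sum_{i+j=l}(-1)^j(1_i\otimes\Delta_j)U_{i,j}=0,\qquad l\ge1.
\end{equation}
By \eqref{rule}, $(1_i\otimes\Delta_j)U_{i,j}$ is the sum of $T_\sigma$ over the arrangements made of an increasing run of length $i$ followed by a decreasing run of length $j$. The largest item either ends the first run or starts the second. Assigning it to the other run keeps the arrangement and changes the sign. This proves \eqref{antipode}.

Represent $\A$ faithfully on a Hilbert space, which we leave implicit. Let $x_{m,n}:\Hi_T^n\to\Hi_T^m$ be the blocks of $x$ in the Fock representation; each has norm at most $\norm x_F$. Put $\widehat C_{m,n}=C_{m,n}P_n$. By \eqref{adjoint},
$$x_{m,n}=\sum_{0\le i\le\min(m,n)}(\widehat C_{m-i,n-i}\otimes1_i)\,U_{n-i,i}.$$
We claim that this system is inverted by
\begin{equation}\label{inverse}
\widehat C_{m,n}=\sum_{0\le j\le\min(m,n)}(-1)^j(x_{m-j,n-j}\otimes\Delta_j)\,U_{n-j,j}.
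\end{equation}
Indeed, substitute the previous formula and apply \eqref{coassoc}. The right-hand side becomes
$$\sum_l\Big(\widehat C_{m-l,n-l}\otimes\sum_{i+j=l}(-1)^j(1_i\otimes\Delta_j)U_{i,j}\Big)U_{n-l,l},$$
and only $l=0$ survives, by \eqref{antipode}.

We read the $j$-th term of \eqref{inverse} as a composition
$$\Hi_T^n\longrightarrow\Hi_T^{n-j}\otimes\Hi_T^j\longrightarrow\Hi_T^{m-j}\otimes\Hi_T^j\longrightarrow\Hi_T^m.$$
The first and last arrows have norm at most $\sqrt{c_\theta}$, by Lemma \ref{lem:gram}. The middle one has norm at most $\theta^{\binom j2}\norm x_F$, since $\Delta_j$ commutes with $P_j$. Finally, the norm of $\widehat C_{m,n}$ from $\Hi_T^n$ to $\Hi_T^m$ is $\Vert P_m^{1/2}C_{m,n}P_n^{1/2}\Vert$.
\end{proof}

\subsection{A decomposition of the product of two words}

In any representation, define an operator on $\Hi^r\otimes\K$ by
$$G_r=(1_r\otimes A_r)\,\beta_r\,(1_r\otimes A_r^*).$$
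For the relations \eqref{qccr}, its $(u,v)$ entry is $q^{r^2}\pi(a_v(a_u)^*)$. Thus $G_r$ is a permuted version of $A_r^*A_r$, whose $(u,v)$ entry is $\pi((a_u)^*a_v)$. The definition displays it as an ordered product on a space with $r$ more legs.

\begin{prop}\label{prop:decomp}
In every representation and for every $n$,
$$A_n^*A_n=\sum_{r=0}^nU_{n-r,r}^*\,(P_{n-r}\otimes G_r)\,U_{n-r,r}.$$
\end{prop}

\begin{proof}
The entries of both sides are images of elements of $\W_T$ which do not depend on the representation. By Lemma \ref{lem:coeff}, it suffices to check the identity in the Fock representation, on each $\Hi^n\otimes\Hi^j$.

By \eqref{adjoint}, the left-hand side is $(P_n\otimes1_j)U_{n,j}$. This is the sum of $T_\sigma$ over the permutations of $n+j$ items such that those which end in the last $j$ positions keep their relative order. Given such a $\sigma$, call an item of the first block (of length $n$) \emph{staying} or \emph{leaving}, according to whether it ends in that block or not. Call an item of the second block \emph{entering} if it ends in the first block. There are $r$ leaving and $r$ entering items, for some $r\le\min(n,j)$. Then $\sigma$ factors uniquely into the following steps.
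\begin{enumerate}
\item Move the leaving items to the end of the first block, keeping the order in both groups.
\item Move the entering items to the front of the second block in the same way, then permute them.
\item Exchange the block of leaving items with the block of entering items.
\item Permute the staying items.
\item Interleave the staying items with the entering ones.
\end{enumerate}
Conversely, each choice of these steps gives such a $\sigma$. No pair of items is exchanged twice, so \eqref{rule} applies. Step 1 sums to $U_{n-r,r}$. Steps 2 and 3 sum to $G_r$, by \eqref{adjoint}. Steps 4 and 5 sum to $P_{n-r}$ and $U_{n-r,r}^*$. The terms with $r>j$ vanish on $\Hi^n\otimes\Hi^j$, again by \eqref{adjoint}.
\end{proof}

\subsection{The norm of the row operators}

\begin{lemma}\label{lem:row}
There is a constant $R_\theta$ such that $\Vert A_nP_n^{-1/2}\Vert^2\le R_\theta$ in every representation and for every $n$.
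\end{lemma}

\begin{proof}
Set $V_n=A_nP_n^{-1/2}$ and $\rho_n=\norm{V_n}^2$. These numbers are finite, and $\rho_0=1$. By Lemma \ref{lem:inter} and its adjoint,
$$(1_r\otimes P_r^{1/2})\,\beta_r\,(1_r\otimes P_r^{1/2})=(P_r^{1/2}\otimes1_r)\,\beta_r\,(P_r^{1/2}\otimes1_r).$$
An operator on the first $r$ legs commutes with $1_r\otimes V_r$. Hence
$$G_r=P_r^{1/2}\,(1_r\otimes V_r)\,\beta_r\,(1_r\otimes V_r^*)\,P_r^{1/2}\le\theta^{r^2}\rho_r\,P_r.$$
We insert this in Proposition \ref{prop:decomp} and apply Lemma \ref{lem:gram} to the terms with $r<n$. This gives
$$\rho_n\le\theta^{n^2}\rho_n+c_\theta\sum_{r<n}\theta^{r^2}\rho_r,\qquad n\ge1.$$
Put $c=c_\theta/(1-\theta)$ and $S_n=\sum_{r\le n}\theta^{r^2}\rho_r$. Then $\rho_n\le cS_{n-1}$, so that $S_n\le(1+c\,\theta^{n^2})S_{n-1}$. Since $S_0=1$, we may take $R_\theta=c\prod_{n\ge1}(1+c\,\theta^{n^2})$.
\end{proof}

\subsection{The action of the sign operator on levels}

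From now on we work under the assumptions of Theorem \ref{thm:syk}. We set $w=\eps^{-1/4}$, which is of order $N^{1/8}$. We need two bounds on the blocks of $\Gamma$. The first one says that high levels are weakly coupled.

\begin{lemma}\label{lem:off}
For large $N$ and all $s,t,t'\ge0$,
$$\norm{(E_s\otimes E_t)\,\Gamma\,(E_{t'}\otimes E_s)}\le e^{16N\eps^2}\,4^s\,w^{2s-t-t'}.$$
\end{lemma}

\begin{proof}
Let $D_z=\mathrm{diag}(1,z)$ in the basis $(f_0,f_1)$, so that $D_z^{\otimes N}=\sum_tz^tE_t$. With $u=1/(2w)$, consider
$$Z=(D_u\otimes D_w)(1-2hh^*)(D_w\otimes D_u).$$
The block in the statement is $u^{-2s}w^{-t-t'}$ times the same block of $Z^{\otimes N}$. So it is enough to prove that $\norm Z\le1+16\eps^2$.

We have $Z=D_{1/2}\otimes D_{1/2}-2\phi\phi'^*$, where $\phi=(D_u\otimes D_w)h$ and $\phi'=(D_w\otimes D_u)h$. Write $f_{ab}=f_a\otimes f_b$. Since $|1\rangle=\sqrt\eps f_0+\sqrt{1-\eps}f_1$, both $\phi$ and $\phi'$ equal
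$$\eps f_{00}+\tfrac12f_{11}+O(\eps^{1/4}),$$
with a remainder orthogonal to $f_{00}$. Decompose $Z$ along $\C f_{00}\oplus f_{00}^\perp$. The first diagonal block is $1-2\eps^2$. The off-diagonal blocks have norm at most $2\eps$ for large $N$. The second diagonal block tends to $\mathrm{diag}(\frac12,\frac12,-\frac14)$. Therefore
$$\norm Z\le\norm{\begin{pmatrix}1&2\eps\\2\eps&3/4\end{pmatrix}}\le1+16\eps^2.\qedhere$$
\end{proof}

The second bound says that a vector of low level cannot determine the parity of $|I\cap J|$.

\begin{lemma}\label{lem:diag}
For each $s\ge0$ there is $\vartheta_s<1$ such that $\norm{(E_s\otimes E_s)\Gamma(E_s\otimes E_s)}\le\vartheta_s$ for large $N$.
\end{lemma}

\begin{proof}
Constants in this proof depend only on $s$ and $\alpha$. Let $\zeta$ be a unit vector in the range of $E_s\otimes E_s$. Its coordinates are $G(I,J)\sqrt{\mu(I)\mu(J)}$, where $G$ has degree at most $2s$. Let $\nu$ be the probability measure $|G|^2\,\mu\otimes\mu$. Then $\langle\zeta,\Gamma\zeta\rangle=\E_\nu(-1)^{|I\cap J|}$. As the block is self-adjoint, it suffices to bound from below the $\nu$-probability of each parity of $|I\cap J|$.

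Let $\Pi_x$ be the projection onto $f_0\otimes f_0$ at the site $x$. Since $\langle h,f_0\otimes f_0\rangle=\eps$,
$$\nu(x\in I\cap J)\le2\eps^2+2\norm{(1-\Pi_x)\zeta}^2,\qquad\text{while}\qquad\sum_x\norm{(1-\Pi_x)\zeta}^2\le2s.$$
Hence $\E_\nu|I\cap J|\le2N\eps^2+4s$. In the same way, $\E_\nu|I|$ and $\E_\nu|J|$ are at most $2k+2s$. By Markov's inequality there is an integer constant $K$ such that, for large $N$, the set
$$\mathcal G=\{(I,J):|I\cap J|\le K,\ |I\cup J|\le N/2\}$$
has $\nu(\mathcal G)\ge1/2$.

Fix a parity and a pair $(I,J)\in\mathcal G$. Let $Y_j$ be a uniformly random subset of size $j$ of the complement of $I\cup J$. The probability that $Y_j$ contains $r$ prescribed points is a polynomial of degree $r$ in $j$. Therefore $j\mapsto\E\,G(I\cup Y_j,J\cup Y_j)$ is a polynomial of degree at most $2s$. There are $2s+1$ values of $j\in\{0,\dots,4s+1\}$ for which $|I\cap J|+j$ has the chosen parity. Lagrange interpolation from these values to $j=0$ gives
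$$|G(I,J)|^2\le C\sum_j\E\,|G(I\cup Y_j,J\cup Y_j)|^2,$$
the sum being over those $2s+1$ values.

We multiply by $\mu(I)\mu(J)$ and sum over $\mathcal G$. For a given $j$, a pair $(I',J')=(I\cup Y_j,J\cup Y_j)$ arises in at most $\binom{K+j}j$ ways. Each of them carries the weight
$$\frac{\mu(I)\mu(J)}{\binom{N-|I\cup J|}j}\le\frac{\mu(I')\mu(J')}{\eps^{2j}\binom{N/2}j}\le C'\mu(I')\mu(J'),$$
where we used $N\eps^2\to\alpha>0$. Thus $1/2\le\nu(\mathcal G)\le C''\,\nu(|I\cap J|\text{ has the chosen parity})$.
\end{proof}

\subsection{The number of bosons in a low level}

Let $p=p_N$ be bounded by a power of $N$. Define
$$\BB_i:\K_N^p\to\h\otimes\K_N^p,\quad\xi\mapsto\sum_I|I\rangle\otimes B_{i,I}\xi,\qquad\qquad M_t=\norm{E_t\BB_i}^2.$$
By symmetry, $M_t$ does not depend on $i$. Since $\BB_i^*\BB_i\le p$, we have $M_t\le p$. The next proposition improves this bound drastically.

\begin{prop}\label{prop:boot}
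For each fixed $t$, we have $M_t\le N^{o(1)}$.
\end{prop}

\begin{proof}
We drop the index $i$. By duality, $M_s$ is at most the supremum of $\Vert\sum_IB_I^*\xi_I\Vert^2$ over the unit vectors $\xi=\sum_I|I\rangle\otimes\xi_I$ in $E_s\h\otimes\K_N^p$. By \eqref{twisted},
$$\Big\Vert\sum_IB_I^*\xi_I\Big\Vert^2\le1+\Big|\sum_{I,J}(-1)^{|I\cap J|}\langle B_J\xi_I,B_I\xi_J\rangle\Big|.$$
The last sum is again a permuted product, and again we add a leg. Let
$$\eta=(1\otimes\BB)\xi=\sum_{I,J}|I\rangle\otimes|J\rangle\otimes B_J\xi_I,$$
and let $\Sigma$ be the flip of $\h\otimes\h$. The sum equals $\langle\eta,\Gamma\Sigma\eta\rangle$. Write $\eta=\sum_t\eta_t$ with $\eta_t=(E_s\otimes E_t)\eta$. Then $\norm{\eta_t}^2\le M_t$, and $\Sigma\eta_{t'}$ lies in the range of $E_{t'}\otimes E_s$. We apply Lemma \ref{lem:diag} to the term $t=t'=s$. To the other terms we apply Lemma \ref{lem:off} or the bound $\norm\Gamma=1$. For fixed $s$ and large $N$, we obtain
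\begin{equation}\label{system}
(1-\vartheta_s)M_s\le1+C_s\sum_{(t,t')\ne(s,s)}w^{-(t+t'-2s)_+}\sqrt{M_tM_{t'}}.
\end{equation}

Choose an integer $R$ with $1+p\le w^R$ for large $N$. The terms of \eqref{system} with $t+t'>2s+R$ add up to $o(1)$, and only boundedly many terms remain. Suppose that the proposition fails. We pass to a subsequence along which all the limits
$$x_t=\lim\frac{\log(1+M_t)}{\log w}\in[0,R]$$
exist, and one of them is positive. By \eqref{system}, whenever $x_s>0$ there is a pair $(t,t')\ne(s,s)$ with
\begin{equation}\label{subharmonic}
x_s\le\frac{x_t+x_{t'}}2-(t+t'-2s)_+.
\end{equation}
Take $0<\lambda\le1$ so small that $\sup_t(x_t-\lambda\sqrt t)>0$. Since $(x_t)$ is bounded, the supremum is attained at some $s$. Then $x_s>0$, and $x_t-x_s\le\lambda(\sqrt t-\sqrt s)$ for all $t$. So \eqref{subharmonic} implies
$$(t+t'-2s)_+\le\lambda\Big(\frac{\sqrt t+\sqrt{t'}}2-\sqrt s\Big).$$
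If $t+t'\le2s$, the right-hand side is negative, because the square root is strictly increasing and strictly concave. If $t+t'-2s\ge1$, it is at most $\sqrt{(t+t'-2s)/2}$, which is less than $t+t'-2s$. Both cases are impossible.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm:ineq}}

Write $x$ in the normal form \eqref{normal}. For each of its terms,
$$\widehat\pi(W(C_{m,n}))=(A_mP_m^{-1/2})\,(P_m^{1/2}C_{m,n}P_n^{1/2})\,(A_nP_n^{-1/2})^*.$$
By Lemmas \ref{lem:coeff} and \ref{lem:row}, this operator has norm at most $K_\theta\norm x_F$, where
$$K_\theta=R_\theta\,c_\theta\sum_{j\ge0}\theta^{\binom j2}.$$
There are at most $(L+1)^2$ terms.\qed

\subsection{Proof of Theorem \ref{thm:faithful} and Corollary \ref{cor:cuntz}}

Since $\A$ commutes with $\pi(\W_T)$, the map $\widehat\pi$ is a $*$-homomorphism. If $x$ has degree at most $L$, Theorem \ref{thm:ineq} applied to $(x^*x)^n$ gives
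$$\norm{\widehat\pi(x)}^{2n}\le K_\theta\,(2Ln+1)^2\,\norm x_F^{2n}.$$
We take $2n$-th roots and let $n\to\infty$ to get $\norm{\widehat\pi(x)}\le\norm x_F$.

With $\A=\C$, this says that the universal norm is the Fock norm, so $\pi_F$ is faithful on $C^*(\W_T)$. With $\A$ arbitrary, it says that the maximal tensor norm on $\A\otimes C^*(\W_T)$ is at most the minimal one. This is nuclearity.

Kuzmin's theorem \cite{Kuz} states that, for the relations \eqref{qccr} with $|q|<1$, the algebra $C^*(\ell_1,\dots,\ell_d)$ is isomorphic to the Cuntz--Toeplitz algebra. Corollary \ref{cor:cuntz} follows.\qed

\subsection{The approximate commutation relations}

\begin{prop}\label{prop:approx}
Let $p=p_N$ be bounded by a power of $N$. Then
$$\norm{(c_i^*c_j-q\,c_jc_i^*-\delta_{ij})|_{\K_N^p}}\to0\qquad\text{and}\qquad\limsup_N\norm{c_i|_{\K_N^p}}^2\le\frac1{1-|q|}.$$
\end{prop}

\begin{proof}
We expand the kernel $(-1)^{|I\cap J|}$ in levels. Put $y=\sqrt{\eps/(1-\eps)}$, and let $z$ be the smaller positive root of $z(1-y^2)=y(1+z^2)$. Then $z=y(1+2y^2+O(y^4))$. The matrix
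$$\Lambda=\begin{pmatrix}1&z\\z&-z^2\end{pmatrix}$$
has the eigenvector $f_0$, which is proportional to $(1,y)$, with eigenvalue $\kappa=1+yz$. Its other eigenvalue is $\kappa\varrho$, where $\varrho=-2z^2/\kappa^2=O(N^{-1/2})$. Computing the entries of $\Lambda^{\otimes N}$ in two ways, we find
$$z^{|I|+|J|}(-1)^{|I\cap J|}=\kappa^N\sum_t\varrho^tE_t(I,J).$$
For $|I|=|J|=k$ we have $E_0(I,J)=y^{2k}(1+y^2)^{-N}=\varpi\binom Nk^{-1}$. Here $\varpi$ is the probability that a binomial variable with parameters $N$ and $k/N$ equals $k$. By Stirling's formula, $\varpi^{-1}=O(\sqrt k)=O(N^{1/4})$. For such $I$ and $J$,
$$\binom Nk^{-1}(-1)^{|I\cap J|}=r_N\binom Nk^{-1}+\frac{r_N}\varpi\sum_{t\ge1}\varrho^tE_t(I,J),\qquad r_N=\Big(\frac{1+yz}{1+y^2}\Big)^N\Big(\frac yz\Big)^{2k}.$$
Since $Ny^4\to\alpha$ and $ky^2\to\alpha$, we have $\log r_N=2Ny^4-4ky^2+o(1)\to-2\alpha$.

Summing \eqref{twisted} over $I$ and $J$ now gives, on $\K_N^p$,
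\begin{equation}\label{error}
c_i^*c_j=\delta_{ij}+(-1)^kr_N\,c_jc_i^*+(-1)^k\frac{r_N}\varpi\sum_{t\ge1}\varrho^t\,\BB_j^*E_t\BB_i.
\end{equation}
The last term has norm at most $O(N^{1/4})\sum_{t\ge1}|\varrho|^tM_t$. For $t$ larger than a suitable constant we use $M_t\le p$, and for the other values of $t$ we use Proposition \ref{prop:boot}. The resulting bound is $N^{-1/4+o(1)}$.

Let $\gamma_N=\Vert c_i|_{\K_N^p}\Vert^2$. The operator $c_i^*$ maps $\K_N^p$ into itself, so its restriction has squared norm at most $\gamma_N$. With $i=j$, \eqref{error} yields $\gamma_N\le1+r_N\gamma_N+o(1)$. This proves the second assertion. The first one then follows from \eqref{error}, as $(-1)^kr_N\to q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:syk}}

\paragraph{An exact representation.}
Fix a free ultrafilter $\omega$ on the even integers. Consider the bounded sequences $\xi_N\in\C^{D_N}\otimes\K_N^{p_N}$, where $p_N$ may be any polynomially bounded sequence. Let $\K$ be the Hilbert space obtained from them by separation and completion for the form $\lim_\omega\langle\xi_N,\eta_N\rangle$. By Proposition \ref{prop:approx}, the $c_i$ define bounded operators on $\K$ which satisfy \eqref{qccr} exactly. Call this representation $\pi$.

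Bounded sequences in $\prod_NM_{D_N}(\C)$ also act on $\K$, and they form a $C^*$-algebra $\A$ which commutes with $\pi$. The coefficients of the $F_N$ define a polynomial $F_\omega$ with coefficients in $\A$. Let $x=F_\omega(a_1+a_1^*,\dots,a_d+a_d^*)$. If $Q$ is a projection of finite rank on the Fock space, then $QF_\omega(s)Q$ is a finite matrix over $\A$. Its norm is at most $\lim_\omega\norm{QF_N(s)Q}$. Taking the supremum over $Q$ gives $\norm x_F\le\lim_\omega\norm{F_N(s)}$.

Theorem \ref{thm:faithful} bounds $\norm{\widehat\pi(x)}$ by the same quantity. As $\omega$ is arbitrary, for every polynomially bounded $p_N$ we get
\begin{equation}\label{truncated}
\norm{F_N(c+c^*)|_{\C^{D_N}\otimes\K_N^{p_N}}}\le\norm{F_N(s)}+o(1).
\end{equation}

\paragraph{The upper bound.}
We may assume $C\ge1$. Let $L$ bound the degrees of the $F_N$, and set $n=\lceil N^{C+1}\rceil$ and $p_N=2Ln$. For a constant unit vector $\xi$,
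$$\E\big\langle\xi,\big(F_N(X^N)^*F_N(X^N)\big)^n\xi\big\rangle=\big\langle\xi,\big(F_N(c+c^*)^*F_N(c+c^*)\big)^n\xi\big\rangle_{L^2}.$$
All the intermediate vectors on the right have degree at most $p_N$. We apply \eqref{truncated} and sum over an orthonormal basis. For any fixed $\delta>0$ and large $N$,
$$\E\norm{F_N(X^N)}^{2n}\le\E\Tr\big(F_N(X^N)^*F_N(X^N)\big)^n\le D_N\,2^{N/2}\big(\norm{F_N(s)}+\delta\big)^{2n}.$$
The norms $\norm{F_N(s)}$ are bounded and $\log(D_N2^{N/2})=o(n)$. By Markov's inequality, the probability that $\norm{F_N(X^N)}\ge\norm{F_N(s)}+2\delta$ is at most $e^{-cn}$ for some $c>0$. The Borel--Cantelli lemma gives \eqref{upper}.

\paragraph{Moments and the lower bound.}
Now let $F$ be a fixed scalar polynomial and $D_N=1$. A sequence of constant unit vectors $\xi_N$ defines a unit vector of $\K$ which is annihilated by every $\pi(a_i^*)$. In such a vector, the expectation of a normal form \eqref{normal} is $C_{0,0}$, just as in the vacuum. Hence $\langle\xi_N,\E F(X^N)\,\xi_N\rangle\to\tau(F(s))$ for every choice of the $\xi_N$. In particular $\E\tr F(X^N)\to\tau(F(s))$.

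Let $\mathcal D_iF$ be the cyclic derivative of $F$. The derivative of $\tr F(X^N)$ with respect to $g_{i,I}$ is $\binom Nk^{-1/2}\tr(\psi_I\,\mathcal D_iF(X^N))$. The $\psi_I$ are orthonormal for $\tr$. So the Gaussian Poincar\'e inequality and Bessel's inequality give
$$\mathrm{Var}\big(\tr F(X^N)\big)\le\binom Nk^{-1}\sum_i\E\tr|\mathcal D_iF(X^N)|^2=O\Big(\binom Nk^{-1}\Big).$$
This is summable, hence $\tr F(X^N)\to\tau(F(s))$ almost surely. Applying this to $(F^*F)^r$, we find almost surely
$$\liminf_N\norm{F(X^N)}\ge\sup_r\tau\big((F(s)^*F(s))^r\big)^{1/2r}=\norm{F(s)},$$
where the equality holds because $\tau$ is faithful. With \eqref{upper}, this proves the convergence of $\norm{F(X^N)}$.

Almost surely, both limits hold simultaneously for all polynomials with coefficients in $\mathbb Q+\mathbf i\mathbb Q$. On that event the norms $\Vert X_i^N\Vert$ are bounded, so the limits extend to all polynomials.\qed

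\end{document}
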